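\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\SU}{{\mathrm{SU}}}
\newcommand{\wt}{\widetilde}
\numberwithin{equation}{section}

\begin{document}

\title{Non-formal Hamiltonian actions with highly independent weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $k\geq 3$ and $n\geq k+2$ we construct infinitely many homotopy types of closed, simply-connected symplectic $2n$-manifolds with a Hamiltonian GKM$_k$ action. They all have the GKM graph of the same subtorus action on a projective toric variety, but none of them is formal, so none is homotopy equivalent to a K\"ahler manifold. For $n=k$ such examples cannot exist, and in the remaining case $n=k+1$ we obtain them for $k=4$. The manifolds are distinguished by the homology of their universal torus bundles.
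\end{abstract}

\maketitle

\section{Introduction}

A Hamiltonian torus action on a closed symplectic $2n$-manifold is said to be of type GKM$_k$ if it has finitely many fixed points and any $k$ weights at a fixed point are linearly independent. The parameter $k$ interpolates between two situations. For $k=2$ we have the setting of Goresky--Kottwitz--MacPherson \cite{GKM}, in which the rational cohomology ring is computed by a labelled graph. For $k=n$ the action is toric, and Delzant's theorem \cite{Delzant} says that the manifold is a projective variety.

It is natural to ask how much of this rigidity survives for smaller $k$. Tolman \cite{Tolman} and Woodward \cite{Woodward} found Hamiltonian GKM$_2$ actions in dimension $6$ without an invariant K\"ahler structure; further examples are in \cite{GKZfib}. Lindsay and Panov \cite{LP} showed that some invariant symplectic forms on Tolman's manifold are not compatible with any K\"ahler metric. The underlying smooth manifold, however, is K\"ahler \cite{GKZ6}. In \cite[Section 1]{KSZ} it is recorded as a long-standing open problem to find a Hamiltonian torus manifold with isolated fixed points that cannot be made K\"ahler.

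Larger values of $k$ make such examples harder to come by. Tolman's obstruction is read off from a two-dimensional face of the action, whereas for a GKM$_k$ action all faces of dimension less than $k$ are toric manifolds. Goertsches and Solomadin \cite{GS} proved that the graph of every Hamiltonian GKM$_4$ action extends to a torus graph. It is known that the graph of a Hamiltonian GKM action need not determine the homotopy type \cite{GKZrigid}, but one might still expect that for large $k$ the manifold is K\"ahler, or at least has the rational homotopy type of a K\"ahler manifold.

In this paper we show that no value of $k$ is large enough. Recall that closed K\"ahler manifolds are formal in the sense of rational homotopy theory \cite{DGMS}.

\begin{theorem}\label{thm:intro}
Let $k\geq 3$, and assume that $n\geq k+2$ or $(k,n)=(4,5)$. Then there is a smooth projective toric variety $M_0$ of complex dimension $n$, and a $k$-dimensional subtorus $T$ acting on it in GKM$_k$ fashion, such that the following holds. There are infinitely many closed, simply-connected symplectic $2n$-manifolds with an effective Hamiltonian $T$-action that
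\begin{enumerate}
\item have the same signed GKM graph as $M_0$,
\item are pairwise not homotopy equivalent, and
\item are not formal.
\end{enumerate}
In particular, none of them is homotopy equivalent to a closed K\"ahler manifold.
\end{theorem}

This solves the problem from \cite{KSZ} within the class of GKM$_k$ actions, for every $k$. As $T$ has dimension $k$, the weights are as independent as they can be, and for $n=k+2$ the complexity of the action is only two. By Delzant's theorem there are no examples with $n=k$. We do not decide the cases $n=k+1$, $k\neq 4$.

We leave the toric variety unchanged near all orbits with nontrivial stabilizer, and modify it over a ball in the momentum image. Twisting over the momentum image is the idea behind the paintings of Karshon and Tolman \cite{KT}. In complexity two we blow up a submanifold that winds around a homotopy class of the reduced space. Blow-ups have been a source of non-K\"ahler and non-formal symplectic manifolds since \cite{McDuff, BT}, and Lambrechts and Stanley \cite{LS} showed that their rational homotopy type can depend on the embedding. The difficulty in our situation is that the twisting has to take place in degree $k$, with $k$ arbitrarily large, and has to remain visible once the action is forgotten. For this we use a polygon with $k+3$ edges as reduced space, together with a polytope in which one facet is disjoint from many others. We detect the twisting by an explicit cohomology class of the moment-angle manifold.

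\section{GKM actions and universal torus bundles}\label{sec:prelim}

Consider an effective Hamiltonian action of a torus $T$ on a closed, connected symplectic manifold $M$.

\begin{definition}
The action is of type GKM$_k$, for $k\geq 2$, if its fixed point set is finite and any $k$ weights at a fixed point are linearly independent. Its \emph{signed GKM graph} has the fixed points as vertices and the invariant $2$-spheres as edges. An oriented edge is labelled by the weight of the sphere at its initial point.
\end{definition}

By Morse theory such a manifold is simply-connected, and its homology is free and concentrated in even degrees. Hence \cite[Theorem 7.2]{GKM} applies and gives:

\begin{proposition}\label{prop:gkm}
The GKM graph determines the ring $H^*(M;\QQ)$.
\end{proposition}

For a closed, simply-connected manifold $M$ we denote by $\wt M\to M$ the \emph{universal torus bundle}, i.e., the principal torus bundle whose Chern classes form a basis of $H^2(M;\ZZ)$. The homotopy type of $\wt M$ depends only on that of $M$. A principal torus bundle with $2$-connected total space is universal. For a field $\FF$ we write $b(\,\cdot\,;\FF)$ for the sum of the Betti numbers with coefficients in $\FF$.

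\begin{lemma}\label{lem:criterion}
Let $M_m$, $m\geq 0$, be closed, simply-connected manifolds with isomorphic rational cohomology rings, such that $M_0$ is formal. Assume that
\begin{enumerate}
\item[(a)] $b(\wt M_m;\QQ)<b(\wt M_0;\QQ)$ for all but finitely many $m$, and
\item[(b)] $b(\wt M_\ell;\FF_\ell)=b(\wt M_0;\FF_\ell)$ for every prime $\ell$.
\end{enumerate}
Then infinitely many of the $M_m$ are non-formal and pairwise not homotopy equivalent.
\end{lemma}

\begin{proof}
If $M$ is formal, then a model for $\wt M$ is the Koszul complex $H^*(M;\QQ)\otimes\Lambda(t_1,\ldots,t_s)$, where $dt_1,\ldots,dt_s$ is a basis of $H^2(M;\QQ)$. So $b(\wt M;\QQ)$ then depends only on the rational cohomology ring of $M$. By (a), almost all $M_m$ are not formal.

For every large prime $\ell$ we have
\[
b(\wt M_\ell;\FF_\ell)=b(\wt M_0;\FF_\ell)\geq b(\wt M_0;\QQ)>b(\wt M_\ell;\QQ),
\]
so that $H_*(\wt M_\ell;\ZZ)$ has $\ell$-torsion. The homology of a closed manifold has torsion at only finitely many primes. Hence the $M_\ell$ represent infinitely many homotopy types.
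\end{proof}

We will verify condition (a) by means of the following observation.

\begin{lemma}\label{lem:pencil}
Let $L_0,L_1\colon V\to W$ be linear maps of finite-dimensional real vector spaces. If there is $\gamma\in\ker L_0$ with $L_1\gamma\notin\im L_0$, then $\rk(L_0+mL_1)>\rk L_0$ for all but finitely many $m$.
\end{lemma}

\begin{proof}
Choose $v_1,\ldots,v_s$ whose images form a basis of $\im L_0$. The vectors $(L_0+mL_1)v_i$ and $L_1\gamma$ are linearly independent for $m=0$, hence for all but finitely many $m$. For $m\neq 0$ they lie in the image of $L_0+mL_1$.
\end{proof}

Next we compute the universal torus bundle of a blow-up.

\begin{lemma}\label{lem:blowup}
Let $Y$ be a closed, simply-connected manifold, and $\iota\colon B\to Y$ an embedding of a closed, connected manifold whose normal bundle $N$ is a complex vector bundle of rank two. Let $\wt B=\iota^*\wt Y$, with induced embedding $\wt\iota\colon\wt B\to\wt Y$, and assume that $c_1(N)$ pulls back to zero on $\wt B$. Then the blow-up $X$ of $Y$ along $\iota(B)$ satisfies
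\[
b(\wt X;\FF)=2\,b(\wt Y;\FF)+2\,b(\wt B;\FF)-4\rk\big(\wt\iota_*\colon H_*(\wt B;\FF)\to H_*(\wt Y;\FF)\big)
\]
for every field $\FF$.
\end{lemma}

\begin{proof}
The pullback $\widehat X$ of $\wt Y$ to $X$ is the blow-up $\pi\colon\widehat X\to\wt Y$ along $\wt B$. Let $j\colon E\to\widehat X$ be the exceptional divisor and $q\colon E\to\wt B$ its projection. Put $e=j_!(1)$ and $\varepsilon=j^*e$. As $H^2(X;\ZZ)$ is the direct sum of $H^2(Y;\ZZ)$ and the span of the exceptional class, $\wt X$ is the circle bundle over $\widehat X$ with Euler class $e$.

The cohomology of a blow-up (see \cite[Section 2]{McDuff}) decomposes as
\[
H^*(\wt Y)\oplus H^{*-2}(\wt B)\overset{\cong}{\longrightarrow}H^*(\widehat X),\qquad (a,\zeta)\longmapsto\pi^*a+j_!q^*\zeta .
\]
We determine multiplication by $e$ in these terms. First, $e\cdot\pi^*a=j_!q^*\wt\iota^{\,*}a$. Second, write
\[
e\cdot j_!q^*\zeta=j_!(\varepsilon\, q^*\zeta)=\pi^*a+j_!q^*\zeta'.
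\]
Applying $\pi_!$, and using $q_!(1)=0$ and $q_!(\varepsilon)=-1$, we obtain $a=-\wt\iota_!\zeta$. Applying $j^*$, and using $\varepsilon^2=q^*c_1(N)\,\varepsilon-q^*c_2(N)$, we obtain $\zeta'=c_1(N)\zeta=0$.

Thus multiplication by $e$ is the map $(a,\zeta)\mapsto(-\wt\iota_!\zeta,\wt\iota^{\,*}a)$, which by Poincar\'e duality has rank $2\rk\wt\iota_*$. The claim follows from the Gysin sequence.
\end{proof}

\section{A family of toric manifolds}\label{sec:toric}

We fix $k\geq 3$. Let $Q\subset\RR^c$ be one of the following Delzant polytopes, with a distinguished vertex $p$:
\begin{enumerate}
\item $c=2$, and $Q$ is a polygon with edges $E_0,\ldots,E_{k+2}$, numbered cyclically. We put $p=E_1\cap E_2$.
\item $c=1$, and $Q$ is an interval with end points $E_0$ and $E_1$. We put $p=E_1$.
\end{enumerate}
We write $q_i\geq 0$ for the inequality that defines $E_i$, normalized so that its linear part $\nu_i$ is primitive and integral. Choose numbers $\kappa_0>\kappa_1>\cdots>\kappa_k>0$ such that $q_0>\kappa_0$ at all vertices of $Q$ outside $E_0$. Then $q_0>\kappa_0$ on every facet that is disjoint from $E_0$. For $R>\sum_j\kappa_j$ we define
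\[
P=\Big\{(x,y)\in Q\times\RR^{k+1}\ \Big|\ \sum_{j=0}^k y_j=R,\quad y_j\geq 0,\quad y_j+q_0(x)\geq\kappa_j\ \text{ for all } j\Big\}.
\]
This is a polytope of dimension $k+c$. We use the lattice $\ZZ^c\oplus\Lambda$, where $\Lambda=\{\eta\in\ZZ^{k+1}\mid\sum_j\eta_j=0\}$.

\begin{lemma}\label{lem:delzant}
$P$ is a Delzant polytope, and its normal fan does not depend on $R$.
\end{lemma}

\begin{proof}
Let $(x,y)\in P$. As $R>\sum_j\kappa_j$, there is an index $j_0$ for which both inequalities involving $y_{j_0}$ are strict. We use $x$ and the $y_j$ with $j\neq j_0$ as lattice coordinates. Both inequalities involving $y_j$ can be equalities only if $q_0(x)=\kappa_j$, which happens for at most one $j$. In that case $x$ lies in the interior of $Q$, or $c=2$ and $x$ lies in the interior of an edge adjacent to $E_0$. Hence the normals of the facets through $(x,y)$ are always part of a lattice basis. Which sets of facets meet does not depend on $R$.
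\end{proof}

Let $Y$ be the toric manifold of $P$, and $N$ the number of facets of $P$. We recall from \cite[Chapter 6]{BP} that $Y=\wt Y/K$, where
\[
\wt Y=\left\{(z,u,v)\in\CC^N\ \middle|\ \begin{matrix}|z_i|^2=q_i(x),\quad |u_j|^2=y_j,\\ |v_j|^2=y_j+q_0(x)-\kappa_j\end{matrix}\quad\text{for some }(x,y)\in P\right\}
\]
is the moment-angle manifold. The subtorus $K\subset T^N$ acts freely on $\wt Y$. It is the joint kernel of the characters
\begin{equation}\label{eq:characters}
\chi_{\xi,\eta}=\prod_i z_i^{\nu_i(\xi)}\prod_j u_j^{\eta_j}\prod_j v_j^{\eta_j+\nu_0(\xi)},\qquad(\xi,\eta)\in\ZZ^c\oplus\Lambda .
\end{equation}
As $\wt Y$ is $2$-connected, it is the universal torus bundle of $Y$. In the same way we have the moment-angle manifold $\wt Q$ of $Q$, with coordinates $z_i$ and projection $z\mapsto x(z)\in Q$. We let $z_*\in\wt Q$ be the point over $p$ with nonnegative real coordinates.

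Since $q_0(p)>\kappa_0$, the face $\{x=p\}$ of $P$ is the full simplex $\Delta=\{y\geq 0\mid\sum_j y_j=R\}$. It corresponds to a submanifold $B\cong\CC P^k$ of $Y$, whose preimage in $\wt Y$ we denote by $\wt B$. For $c=2$ we let $X_0$ be a toric blow-up of $Y$ along $B$.

\subsection{The subtorus}

A homomorphism $A\colon\ZZ^c\to\Lambda$ defines a surjection $\ZZ^c\oplus\Lambda\to\Lambda$, $(\xi,\eta)\mapsto\eta+A\xi$, and hence a $k$-dimensional subtorus $T\subset T^N/K$. Its momentum map is
\[
\Phi=y+A(x-p).
\]
We use the same letter for the composition of $\Phi$ with $\wt Y\to Y$.

\begin{lemma}\label{lem:generic}
One can choose $A$, independently of $R$, such that the $T$-action on $Y$, and for $c=2$ also that on $X_0$, is of type GKM$_k$.
\end{lemma}

\begin{proof}
Any $k$ edge directions at a vertex of one of the two polytopes span a $k$-dimensional subspace $W$. They stay linearly independent after restriction to $T$ if and only if $W$ is transversal to the graph of $-A$. Graphs form a dense open subset of the Grassmannian of $c$-planes, so this holds for all $A$ outside a proper algebraic subset. There are only finitely many $W$, and they do not depend on $R$.
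\end{proof}

We fix such an $A$. Then we take $R$ so large that there is a closed $k$-dimensional ball $D$ in the interior of $\Delta$ with the following property: for all $b\in D$ and $x\in Q$, all coordinates of $y=b-A(x-p)$ are larger than $\kappa_0$. We obtain a smooth map
\[
s\colon D\times\wt Q\longrightarrow\wt Y,\qquad s(b,z)=\Big(z,\ \big(\sqrt{y_j}\big)_j,\ \big(\sqrt{y_j+q_0(x)-\kappa_j}\big)_j\Big),
\]
where $x=x(z)$ and $y=b-A(x-p)$. It satisfies $\Phi(s(b,z))=b$.

Let $H\subset T^N$ be the preimage of $T$, i.e., the joint kernel of the characters $\chi_{\xi,-A\xi}$.

\begin{lemma}\label{lem:H}
\begin{enumerate}
\item Forgetting the $c$ coordinates $z_i$ with $p\in E_i$ defines an isomorphism $H\cong T^{N-c}$.
\item $H$ acts freely on $\Phi^{-1}(D)\subset\wt Y$. Thus $T$ acts freely on $\Phi^{-1}(D)\subset Y$.
\item The map $(h,b)\mapsto h\cdot s(b,z_*)$ is a diffeomorphism from $H\times D$ onto $\wt B\cap\Phi^{-1}(D)$.
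\end{enumerate}
\end{lemma}

\begin{proof}
The normals $\nu_i$ at any vertex of $Q$ form a lattice basis. By \eqref{eq:characters}, the equations of $H$ can therefore be solved uniquely for the corresponding $c$ coordinates. For the vertex $p$ this gives (1). At a point of $\Phi^{-1}(D)$ no $u_j$ or $v_j$ vanishes, and the vanishing $z_i$ belong to facets through a common vertex of $Q$. This gives (2). Part (3) follows from (1), as $\Phi=y$ on $\wt B$.
\end{proof}

\subsection{Some closed forms}

Choose a smooth function $\rho\colon[0,\infty)\to[0,1]$ that vanishes near $0$ and equals $1$ on $[\kappa_k/2,\infty)$. We write $\theta(w)$ for the argument of a complex number $w\neq 0$. For a nonempty set $J$ of indices of facets of $Q$ that are disjoint from $E_0$ we put
\[
\beta_J=d\rho(|z_0|^2)\wedge d\theta(z_0)\wedge\bigwedge_{i\in J}d\theta(z_i),\qquad
\widehat\beta_J=\beta_J\wedge\bigwedge_{j=0}^k d\theta(u_j).
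\]
These are explicit representatives of classes in the usual multigraded decomposition of the cohomology of a moment-angle manifold, cf.\ \cite[Chapter 4]{BP}.

\begin{lemma}\label{lem:forms}
$\beta_J$ is a smooth closed form on $\wt Q$, and it is not exact. $\widehat\beta_J$ is a smooth closed form on $\wt Y$ that vanishes on $\wt B$.
\end{lemma}

\begin{proof}
On the support of $d\rho(|z_0|^2)$ we have $0<q_0<\kappa_k$. There, $z_0\neq 0$ and $z_i\neq 0$ for $i\in J$, and in $\wt Y$ also $|u_j|^2\geq\kappa_j-q_0>0$. Hence the forms are smooth and closed. On $\wt B$ we have $q_0>\kappa_0$, so $\widehat\beta_J$ vanishes there.

Fix $i\in J$, and a segment in $Q$ that joins the relative interiors of $E_0$ and $E_i$. Consider the points of $\wt Q$ over this segment for which all coordinates with index outside $J\cup\{0\}$ are nonnegative reals. They form a cycle $S^3\times T^{|J|-1}$, on which $\beta_J$ has integral $\pm(2\pi)^{|J|+1}$.
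\end{proof}

\section{Twisted blow-ups}\label{sec:blowups}

In this section $c=2$, so that $Y$ has dimension $2(k+2)$. The facets $E_3,\ldots,E_{k+1}$ are disjoint from $E_0$. We put
\[
J=\{3,\ldots,k+1\},\qquad J'=\{4,\ldots,k+1\}.
\]
As $k\geq 3$, the set $J'$ is not empty. The form $\beta_{J'}$ has degree $k$, and $\widehat\beta_J$ has degree $2k+2$.

By a theorem of McGavran \cite{McGavran}, see also \cite[Theorem 6.3]{BM}, the moment-angle manifold of a polygon with at least four edges is a connected sum of products of two spheres. As $\dim\wt Q=k+5>k$, the group $H_k(\wt Q;\ZZ)$ is spanned by spherical classes. By Lemma \ref{lem:forms} we may therefore fix $\alpha\in\pi_k(\wt Q,z_*)$ with
\begin{equation}\label{eq:alpha}
\int_\alpha\beta_{J'}\neq 0 .
\end{equation}

For $m\geq 0$ let $f_m\colon D\to\wt Q$ be a smooth map that equals $z_*$ near $\partial D$ and represents $m\alpha$. We take $f_0$ to be constant. Using Lemma \ref{lem:H}, we define $\wt\iota_m\colon\wt B\to\wt Y$ to be the inclusion outside $\Phi^{-1}(D)$, and put
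\[
\wt\iota_m\big(h\cdot s(b,z_*)\big)=h\cdot s(b,f_m(b)),\qquad h\in H,\ b\in D.
\]
This map is smooth and $H$-equivariant, and it preserves $\Phi$. It descends to a $T$-equivariant map $\iota_m\colon B\to Y$.

\begin{lemma}\label{lem:symplectic}
$\iota_m$ is an embedding onto a symplectic submanifold.
\end{lemma}

\begin{proof}
The map $\Phi$ separates the $T$-orbits in $B$, and over $D$ it identifies $B$ with $T\times D$. As $\iota_m$ is equivariant and preserves $\Phi$, and $T$ acts freely on $\Phi^{-1}(D)$, the map $\iota_m$ is an injective immersion. On $T\times D$ the pullback of the symplectic form vanishes on the orbits. By the momentum map condition it pairs the orbit directions nondegenerately with the directions of $D$. Hence it is nondegenerate.
\end{proof}

Let $X_m$ be a $T$-equivariant symplectic blow-up of $Y$ along $\iota_m(B)$, of small size \cite{GuSt, Lerman, McDuff}. It carries an effective Hamiltonian $T$-action. For $m=0$ this is the toric manifold $X_0$ from above.

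\begin{proposition}\label{prop:samegraph}
The $T$-action on $X_m$ is of type GKM$_k$ and has the same signed GKM graph as that on $X_0$.
\end{proposition}

\begin{proof}
The embeddings $\iota_m$ and $\iota_0$ agree outside the preimage of a compact subset of the interior of $D$. We may choose the invariant complex structures on the normal bundles, and the tubular neighborhoods, such that they agree outside $\Phi^{-1}(D)$. Then the parts of $X_m$ and $X_0$ over $Y\setminus\Phi^{-1}(D)$ are equivariantly diffeomorphic, with the same weights at the fixed points. By Lemma \ref{lem:H}, $T$ acts freely on the remaining parts. The claim follows from Lemma \ref{lem:generic}.
\end{proof}

The following proposition is the central computation. Let $\mu\colon H\times\wt Y\to\wt Y$ be the action. We regard $\alpha$ also as a class in $H_k(\wt Y)$, via the map $s(b_0,\cdot)$ for some $b_0\in D$. For $a\in H_*(\wt B;\FF)$ we denote by $\bar a$ its image under
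\[
H_*(\wt B;\FF)\longrightarrow H_*(H\times D,H\times\partial D;\FF)\cong H_{*-k}(H;\FF),
\]
and we put $\psi(a)=\mu_*(\bar a\times\alpha)$.

\begin{proposition}\label{prop:central}
\begin{enumerate}
\item In homology with coefficients in any field we have $(\wt\iota_m)_*=(\wt\iota_0)_*+m\psi$.
\item There is $\gamma\in H_{2k+2}(\wt B;\RR)$ with $(\wt\iota_0)_*\gamma=0$ and $\psi(\gamma)\notin\im(\wt\iota_0)_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
A class $a$ is represented by the sum of the chain $\bar a\times D$ and a chain on which $\wt\iota_m$ and $\wt\iota_0$ agree. Hence $(\wt\iota_m)_*a-(\wt\iota_0)_*a$ is represented by $\mu(\bar a\times(\sigma_m-\sigma_0))$, where $\sigma_m\colon D\to\wt Y$ is given by $\sigma_m(b)=s(b,f_m(b))$. As $D$ is contractible, the cycle $\sigma_m-\sigma_0$ represents $m\alpha$. This shows (1).

For $x\in E_2$ let $C_x\subset\wt Y$ be the set of points over $\{x\}\times\Delta$ for which all coordinates other than $z_3,u_0,\ldots,u_k$ are nonnegative reals. As $q_0>\kappa_0$ on $E_2$, the vector $u$ ranges over a full sphere $S^{2k+1}$, and no $v_j$ vanishes. So $C_x\cong S^1\times S^{2k+1}$, except at the end point $E_2\cap E_3$, where the circle collapses. We let $\gamma$ be the class of $C_p\subset\wt B$. In $\wt Y$ this cycle bounds $\bigcup_{x\in E_2}C_x\cong D^2\times S^{2k+1}$, so that $(\wt\iota_0)_*\gamma=0$.

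Let $G\subset H$ be the subtorus on which all coordinates other than $z_1,z_2,z_3$ and $u_0,\ldots,u_k$ are trivial. By Lemma \ref{lem:H}, the coordinates $z_3,u_0,\ldots,u_k$ identify $G$ with $T^{k+2}$, and $\bar\gamma=\pm[G]$. Thus $\pm\psi(\gamma)$ is represented by
\[
G\times S^k\longrightarrow\wt Y,\qquad(g,w)\longmapsto g\cdot s(b_0,\alpha(w)).
\]
We pull back $\widehat\beta_J$ along this map. The form does not involve $z_1$ and $z_2$, and $G$ does not move $z_0$ or the $z_i$ with $i\in J'$. So these coordinates contribute $\alpha^*\beta_{J'}$, which has top degree on $S^k$. Modulo forms on $S^k$, the factors $d\theta(z_3)$ and $d\theta(u_j)$ contribute the volume form of $G$. Therefore, by \eqref{eq:alpha},
\[
\int_{\psi(\gamma)}\widehat\beta_J=\pm(2\pi)^{k+2}\int_\alpha\beta_{J'}\neq 0 .
\]
As $\widehat\beta_J$ vanishes on $\wt B$, the class $\psi(\gamma)$ is not in the image of $(\wt\iota_0)_*$.
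\end{proof}

\begin{proposition}\label{prop:Xm}
The manifolds $X_m$ satisfy conditions (a) and (b) of Lemma \ref{lem:criterion}.
\end{proposition}

\begin{proof}
The $K$-equivariant map $\wt\iota_m$ identifies $\wt B$ with $\iota_m^*\wt Y$. The group $H^2(B;\ZZ)$ is generated by the restriction of the class of the divisor $\{u_0=0\}\subset Y$, so all of it pulls back to zero on $\wt B$. Hence Lemma \ref{lem:blowup} applies, and by Proposition \ref{prop:central} it gives
\[
b(\wt X_m;\FF)=2\,b(\wt Y;\FF)+2\,b(\wt B;\FF)-4\rk_\FF\big((\wt\iota_0)_*+m\psi\big).
\]
Condition (b) is now immediate. Condition (a) follows from Lemma \ref{lem:pencil} and part (2) of Proposition \ref{prop:central}.
\end{proof}

\section{Twisted gluings in complexity one}\label{sec:complexityone}

In this section $c=1$ and $k=4$, so that $Y$ has dimension $10$ and $\wt Q=S^3$. Here $B$ is a divisor, and blowing it up has no effect. Instead, we twist by the action of $\SU(2)$ on the reduced space.

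The circle that acts diagonally on $(z_0,z_1)$, and trivially on $u$ and $v$, is contained in $K$. We have $H=T'\times S^1$, where $S^1$ is this circle and $T'\subset H$ is the subtorus with trivial $z_0$-coordinate. The coordinates $u$ and $v$ identify $T'$ with $T^{10}$. The map $(t,b,z)\mapsto t\cdot s(b,z)$ gives $H$-equivariant identifications
\[
T'\times D\times S^3\cong\Phi^{-1}(D)\subset\wt Y,\qquad T\times D\times S^2\cong\Phi^{-1}(D)\subset Y.
\]
The $u$- and $v$-coordinates of $s$ are real, and the momentum map of $T'$ on $\wt Y$ is an affine function of $\Phi$. Hence, with a suitable sign convention for the angle coordinates $\vartheta_i$ on $T$, the symplectic form on $T\times D\times S^2$ is $\omega_{S^2}+\sum_i d\vartheta_i\wedge db_i$, where $\omega_{S^2}$ is a round area form.

Let $U\cong S^3\times(0,1]$ be a collar of $\partial D$ in $D$. Let $g_m\colon U\to\SU(2)$ be a smooth map whose restriction to $\partial D$ has degree $m$, with $g_0\equiv 1$. The pullback of $\omega_{S^2}$ under $(b,w)\mapsto g_m(b)w$ is of the form
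\[
\omega_{S^2}+d\Big(\sum_i h_i(b,w)\,db_i\Big).
\]
Indeed, up to sign, $\sum_i h_i\,db_i$ is the pairing of $g_m^{-1}dg_m$ with the momentum map of the $\SU(2)$-action on $S^2$. Consequently
\[
(\vartheta,b,w)\longmapsto\big(\vartheta-h(b,w),\,b,\,g_m(b)w\big)
\]
is a $T$-equivariant symplectomorphism of $T\times U\times S^2$ that preserves $\Phi$. We use it to glue $\Phi^{-1}(D)$ back to $Y\setminus\Phi^{-1}(D\setminus U)$, and call the result $Y_m$. This is a closed symplectic manifold with an effective Hamiltonian $T$-action, and $Y_0=Y$. As we only changed the free part of the action, $Y_m$ is of type GKM$_4$ and has the same signed GKM graph as $Y$.

\begin{proposition}\label{prop:Ym}
The manifolds $Y_m$ satisfy conditions (a) and (b) of Lemma \ref{lem:criterion}.
\end{proposition}

\begin{proof}
Put $F=T'\times S^3$, and let $O\subset\wt Y$ be the complement of the preimage of the interior of $D$. Lifting $h$ linearly to the Lie algebra of $T'$, we obtain an $H$-equivariant lift of the gluing map. Scaling $h$ to zero shows that on $\partial D\times F$ this lift is homotopic to
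\[
\varphi_m(b,t,z)=(b,t,g_m(b)z).
\]
The lifted gluing defines a principal $K$-bundle over $Y_m$. Its total space, like $\wt Y$, arises from $O$ by attaching cells of dimension at least four. It is therefore $2$-connected, and we have $\wt Y_m\simeq O\cup_{\varphi_m}(D\times F)$.

By the exact sequence of the pair $(\wt Y_m,O)$,
\begin{equation}\label{eq:Ym}
b(\wt Y_m;\FF)=b(O;\FF)+b(F;\FF)-2\rk_\FF\partial_m,
\end{equation}
where $\partial_m\colon H_*(F;\FF)\to H_{*+3}(O;\FF)$ sends $a$ to the class of $(\varphi_m)_*([\partial D]\times a)$. As $g_m$ has degree $m$, we have $\partial_m=\partial_0+m\psi$. Here $\psi$ vanishes on $H_*(T')\times[S^3]$, and for $\tau\in H_*(T')$ it sends $\tau\times[z_*]$ to $\pm\tau\times[S^3]$, regarded as a class in a fiber over $\partial D$. Condition (b) follows.

Let $G\cong T^5$ be the subtorus of $T'$ with trivial $v$-coordinates, and put $\gamma=[G]\times[z_*]$. Among the $z$-coordinates, $G$ moves only $z_1$, which vanishes at $z_*$. So $G\cdot s(D,z_*)$ is the part over $D$ of the sphere
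\[
S^9=\{(z,u,v)\in\wt Y\mid z=z_*,\ v_j>0\text{ for all }j\}.
\]
The rest of this sphere lies in $O$, which shows that $\partial_0\gamma=0$. On the other hand, the integral of $\widehat\beta_{\{1\}}$ over $\psi(\gamma)=\pm[G\times S^3]$ is
\[
\pm(2\pi)^5\int_{S^3}\beta_{\{1\}}\neq 0 .
\]
Thus $\psi(\gamma)$ is nonzero in $H_*(\wt Y;\RR)$, whereas the image of $\partial_0$ maps to zero there. Condition (a) follows from Lemma \ref{lem:pencil} and \eqref{eq:Ym}.
\end{proof}

\section{The main result}\label{sec:main}

We can now combine the results of the previous sections.

\begin{proof}[Proof of Theorem \ref{thm:intro}]
If $(k,n)=(4,5)$, we put $M_m=Y_m$. If $n\geq k+2$, we put
\[
M_m=X_m\times(\CC P^1)^{n-k-2},
\]
and let $T$ act on the factors $\CC P^1$ by characters that do not depend on $m$. We choose these characters one at a time. Each is taken outside the finitely many hyperplanes spanned by $k-1$ weights at a fixed point of the product constructed so far.

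In both cases $M_0$ is a projective toric manifold, on which $T$ acts as a subtorus. By Proposition \ref{prop:samegraph} and the construction in Section \ref{sec:complexityone}, all $M_m$ are Hamiltonian GKM$_k$ manifolds with the same signed GKM graph. In particular they are simply-connected, and by Proposition \ref{prop:gkm} their rational cohomology rings are isomorphic. The manifold $M_0$ is formal by \cite{DGMS}.

Taking the product with $\CC P^1$ multiplies the universal torus bundle by $S^3$, and hence doubles its total Betti number over every field. So by Propositions \ref{prop:Xm} and \ref{prop:Ym}, the $M_m$ satisfy the assumptions of Lemma \ref{lem:criterion}. Infinitely many of them are therefore non-formal and pairwise not homotopy equivalent. As formality is a homotopy invariant, none of these is homotopy equivalent to a closed K\"ahler manifold.
\end{proof}

\begin{remark}
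Outside the part that lies over $D$, on which $T$ acts freely, $M_m$ is equivariantly diffeomorphic to $M_0$. In particular the two manifolds have the same union of orbits of dimension less than $k$. So the difference between them cannot be seen on any proper face of the action.
\end{remark}

\begin{remark}
By \cite{Delzant}, the manifolds of Theorem \ref{thm:intro} do not admit a toric action for any symplectic form, although their GKM graph extends to that of a toric variety. Thus for no $k$ does the extension theorem of \cite{GS} for Hamiltonian GKM$_k$ graphs lift to an extension theorem for Hamiltonian actions.
\end{remark}

\end{document}
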